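# Degree is not a lower bound on space in polynomial calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** In resolution, refutation width is a lower bound on clause space. It has been open whether degree is likewise a lower bound on monomial space in polynomial calculus. We show that it is not. There are 3-CNF formulas of size polynomial in $s$ that, over every field, are refutable in space $O(s)$ but require degree greater than $s^2$. This gap is optimal up to a constant factor.

## 1. Introduction

Fix a field $\mathbb F$, and let 1 mean true. *Polynomial calculus with resolution* (PCR) [ABRW] has, for each Boolean variable $x$, a twin $\bar x$ standing for $\neg x$. A clause is translated into the product of the negations of its literals. The axioms are these monomials and the polynomials $x^2-x$, $\bar x^2-\bar x$ and $x+\bar x-1$. One may take a linear combination of two lines or multiply a line by a variable.

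A refutation starts with empty memory and ends with the polynomial 1 in memory. Each step downloads an axiom, makes an inference from memory, or erases a line. Its *space* is the largest number of monomials in memory, counted with repetitions. Its *degree* is the largest degree of a line. *Polynomial calculus* (PC) is the same system with $1-x$ in place of $\bar x$. A 3-CNF has at most three literals per clause.

### Previous results

- Atserias and Dalmau [AD] proved that a 3-CNF with resolution clause space $s$ has refutation width at most $s+O(1)$.
- Filmus, Lauria, Mikša, Nordström and Vinyals [F1, F2] studied the analogous question: *is degree a lower bound on space in polynomial calculus?* As evidence for a positive answer, they showed that large width implies large PCR space after XOR substitution.
- Galesi, Kołodziejczyk and Thapen [GKT] proved that a 3-CNF with PCR space $s$ has resolution width $O(s^2)$, and hence degree $O(s^2)$.
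- Papamakarios [P] showed that this quadratic loss is necessary for *resolution width*. That does not answer the question for degree, which can be constant when width is linear, as for Tseitin formulas over $\mathbb F_2$.

There is also an obstacle of size. The related quadratic gap between black and black-white pebbling [KS] uses graphs of size $\exp(\Theta(s\log s))$; see [N]. On formulas that large, a factor of $s$ is less than the logarithm of the formula size.

### New results

**Theorem 1.** For every sufficiently large $s$ there is a 3-CNF $F_s$ with $s^{O(1)}$ clauses such that, over every field:

1. $F_s$ has PC and PCR refutations of space $O(s)$;
2. every PC or PCR refutation of $F_s$ has degree greater than $s^2$.

A randomized algorithm running in time $s^{O(1)}$ outputs such a formula with probability $1-o(1)$.

By [GKT], $F_s$ has space $\Theta(s)$ and degree $\Theta(s^2)$, and no larger gap is possible. Since the size $N$ is polynomial in $s$, even the inequality
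$$\text{degree}\le \text{space}^{2-\varepsilon}\cdot N^{o(1)}$$
fails for every $\varepsilon>0$.

The formulas also require resolution width $\Omega(s^2)$, and so clause space $\Omega(s^2)$ by [AD]. As far as I know, polynomial size is new even for these weaker separations from monomial space.

**Theorem 2.** For every $\varepsilon>0$ there is an infinite family of 3-CNFs, constructible deterministically in time $s^{O(1)}$, with PC and PCR space $O(s)$ and degree at least $s^{2-\varepsilon}$ over every field.

### The idea and its sources

The starting point is Japaridze's proof that induction on bounded games can be executed in polynomial space [J, §3]. He runs an exponentially long chain of short exchanges by replaying its links. He stores at most one partial transcript of each length and recomputes everything else.

We turn this method into a hard formula, without using any theorem of [J]. The formula describes an exponentially long induction with three-move exchanges nested $k$ levels deep. The first move of each exchange has size $p$, and the other two have size one.

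Replay must store one first move per level, and we prove that low-degree reasoning can do no better. This gives degree $\Omega(kp)$. A pending exchange, however, can be recorded in two monomials of high degree. This gives space $O(k+p)$.

Several other ideas are borrowed:

- Nested backward dependencies appear in [KS], and their simulation by stored implications in [N].
- I credit to [P] the use of wide disjunctions in pebbling formulas to separate width from monomial space.
- Reusing variables through an expander is in the spirit of [R]. Storing an exponential object in polynomially many slots is in the spirit of [AM].
- The local reduction in Lemma 9 is in the spirit of [AR].

## 2. The formula

Let $k,p\ge2$, and set
$$w=\lfloor kp/2\rfloor,\qquad q\ge w+3,\qquad T=q^k.$$
We call $0,\dots,T$ *indices*.

A *code* is a tuple $H$ of maps $H_1,\dots,H_p$ from indices to $\{0,\dots,M-1\}$. It has *list size* $\Lambda$ if, for every set $W$ of at most $w$ pairs $(i,y)$, at most $\Lambda$ indices $t$ satisfy $(i,H_i(t))\in W$ for at least $p/2$ values of $i$.

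**Proposition 3.** Given a circuit for a code of list size $\Lambda$, one can construct a 3-CNF that, over every field, has PC and PCR space $O(k+p)$ and requires degree greater than $w/2$. The construction takes time polynomial in $k,p,q,M,\Lambda$ and the circuit size.

Sections 2–5 prove this proposition. Put
$$d=k+3+5(p+1),\qquad \Delta=w^2d+wk(wkq+\Lambda)+w(p+1),$$
and let $Q$ be the least prime greater than $\Delta+M+q$.

A *point* is a nonzero $a\in\mathbb Z_Q$. For a word $u=u_0\dots u_{n-1}$ over $\mathbb Z_Q$, let $h_a(u)=\sum_j u_ja^j$. Distinct words of length $n$ have equal hashes at fewer than $n$ points. If they differ in exactly one letter, they have equal hashes at no point. For an index $t$, we define $h_a(t)$ using its $k+1$ digits in base $q$.

### 2.1 The induction

A *fact* is a pair $(t,i)$ of an index $t$ and a *row* $i\in\{1,\dots,p+2\}$. *Column* $t$ is the set $C_t=\{(t,1),\dots,(t,p)\}$. Write $\ell_t=(t,p+1)$ and $g_t=(t,p+2)$.

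For $0<t<T$, let $t^-$ be $t$ minus the largest power of $q$ dividing $t$. The rules are:

| Rule | Premises | Head | Range |
|---|---|---|---|
| Start | none | $v$ | $v\in C_0\cup\{g_0\}$ |
| Step | $C_t,\ g_t$ | $v$ | $0\le t<T,\ v\in C_{t+1}$ |
| Reply | $C_t$ | $\ell_t$ | $0<t<T$ |
| Answer | $C_{t^-},\ \ell_t$ | $g_t$ | $0<t<T$ |
| End | $C_T$ | none (contradiction) | |

Each fact is the head of at most one rule. The premises of a rule lie in distinct rows.

### 2.2 Polynomially many variables

Introduce a Boolean variable, called a *token*, for each element of $\mathbb Z_Q^5$. Set $H_{p+1}=H_{p+2}=0$. The fact $(t,i)$ is represented by the disjunction of the tokens in
$$S(t,i)=\{(i,\ H_i(t),\ a,\ h_a(t),\ z): a\ne0,\ z\in\mathbb Z_Q\}.$$
The third coordinate of such a token is its *point*.

An *instance* of a rule chooses a *premise token* $x_v\in S(v)$ for each premise $v$. Its clause is
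$$\bigvee_v\neg x_v\ \vee\bigvee_{x\in S(\text{head})}x,$$
with the second part omitted for End.

Encode instances by words $r\in\mathbb Z_Q^d$ listing the type of rule, the digits of $t$, a row, and the premise tokens, with padding. Let every remaining word of length $d$ denote the Start instance with head $g_0$. Write $K_r$ for the clause of $r$.

Fix a polynomial-size circuit of fan-in two which, given $r$ in binary, outputs for every token literal $\lambda$ whether $\lambda\in K_r$.

### 2.3 Polynomially many clauses

The *slots* are a root, of level 0, and the triples $(j,a,z)$, of level $j$, where $1\le j\le d$, $a$ is a point and $z\in\mathbb Z_Q$. A slot $\sigma$ of level $j$ has a variable $\alpha_\sigma$ ("active") and variables $\mathrm{name}(\sigma)$ encoding $j$ letters in binary.

The *chain* for $\alpha\to y_1\vee\dots\vee y_n$ consists of the clauses $\neg e_{i-1}\vee y_i\vee e_i$ for $1\le i\le n$, and the clause $\neg e_n$. Here $e_0$ is $\alpha$, and $e_1,\dots,e_n$ are fresh variables.

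The formula $F$ consists of the following.

- **(F1)** The clause $\alpha_{\rm root}$.
- **(F2)** For each $\sigma$ of level $j<d$ and each $c\in\mathbb Z_Q$, the chain for $\alpha_\sigma\to\bigvee_{\sigma'}\pi_{\sigma,c,\sigma'}$, where $\sigma'$ ranges over level $j+1$.
- **(F3)** The clauses $\pi_{\sigma,c,\sigma'}\to\alpha_{\sigma'}$, and clauses saying bit by bit that $\pi_{\sigma,c,\sigma'}$ implies $\mathrm{name}(\sigma')=\mathrm{name}(\sigma)c$.
- **(F4)** For each $\sigma$ of level $d$, the gate clauses of its own copy of the circuit, with input $\mathrm{name}(\sigma)$ and outputs $\mathrm{in}_{\sigma,\lambda}$.
- **(F5)** For each $\sigma$ of level $d$, the chain for $\alpha_\sigma\to\bigvee_\lambda\mathrm{sel}_{\sigma,\lambda}$, and the clauses $\mathrm{sel}_{\sigma,\lambda}\to\mathrm{in}_{\sigma,\lambda}$ and $\mathrm{sel}_{\sigma,\lambda}\to\lambda$.

This is a 3-CNF, constructible within the stated time.

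## 3. A refutation in space $O(k+p)$

For a partial assignment $\rho$, let $m_\rho$ be the product of the literals it makes true.

The *rank* of a decision tree is 0 at a leaf. At an inner node it is the larger rank of the two children, plus one if their ranks are equal. A path that ends in a leaf, and whose side subtrees have rank at most $n$, therefore has rank at most $n+1$.

The next lemma is the standard argument for tree-like proofs [ET].

**Lemma 4.** Suppose a decision tree of rank $n$ extends $\rho$, and each leaf falsifies a clause whose monomial is an axiom or is in memory. Then $m_\rho$ is derivable in PCR with $n+O(1)$ additional space.

*Proof.* At a leaf, multiply the monomial of the falsified clause by the missing variables, one at a time. At a node querying $x$, treat a child of larger rank first and keep its monomial while treating the other. Then use
$$m_\rho=m_\rho x+m_\rho\bar x-m_\rho(x+\bar x-1),$$
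which takes constant space. ∎

**Lemma 5.** If $\rho$ assigns only tokens and falsifies $K_r$, then it extends to a decision tree of rank at most $d+1$ whose leaves falsify clauses of $F$.

*Proof.* Starting at the root, we visit slots whose names must be the successive prefixes of $r$. At a slot $\sigma$, first query $\alpha_\sigma$ and the name bits. An unexpected answer falsifies (F1) or (F3).

If $\sigma$ has level less than $d$, scan the chain (F2) for the next letter of $r$, querying $y_1,e_1,y_2,e_2,\dots$. An answer $e_i=0$, or the answer $e_n=1$, falsifies a chain clause. An answer $y_i=1$ selects the next slot.

At level $d$, query the gates in topological order. A wrong value falsifies (F4). Then scan the chain (F5). An answer $\mathrm{sel}_{\sigma,\lambda}=1$ falsifies a clause, because either $\lambda\notin K_r$ or $\rho$ falsifies $\lambda$.

The queries at one slot form a path whose side subtrees are leaves or belong to the next level. Each level thus adds at most one to the rank. ∎

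For a fact $v$, let $\mu(v)=\prod_{x\in S(v)}\bar x$.

**Applying a rule.** Suppose $\mu(v)$ is in memory for every premise $v$. Let $\rho$ make all tokens of the head false. For each premise $v$ in turn, query the unassigned tokens of $S(v)$ until one is true. If none is, the clause represented by $\mu(v)$ is false. Once every premise has a true token, some $K_r$ is false, and Lemma 5 applies.

This tree has rank at most $p+d+2$. By Lemma 4 we derive $\mu(\text{head})$, or 1 for End, in additional space $O(k+p)$.

**Storing a pending exchange.** Suppose the monomials of $C_{t^-}$ are in memory. We derive the two-monomial polynomial
$$I_t=\mu(g_t)-\mu(g_t)\mu(\ell_t).$$
Write $S(\ell_t)=\{x_1,\dots,x_n\}$. The preceding construction for Answer, with $x_j=1$ added to $\rho$ in place of scanning $S(\ell_t)$, derives $x_j\mu(g_t)$.

Put $m_j=\mu(g_t)\bar x_1\cdots\bar x_j$ and $P_j=\mu(g_t)-m_j$. Then $P_0=0$, $P_n=I_t$, and
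$$P_j=P_{j-1}+m_{j-1}x_j-m_{j-1}(x_j+\bar x_j-1).$$
So $I_t$ is derivable in additional space $O(k+p)$.

**The refutation.** Derive the monomials of $C_0$ and $g_0$. Then, for $t=0,\dots,T-1$:

1. Derive $I_{t'}$ for every $0<t'<T$ with $(t')^-=t$.
2. If $t>0$, derive $\mu(\ell_t)$ by Reply, and then $\mu(g_t)=I_t+\mu(g_t)\mu(\ell_t)$. Erase $I_t$ and $\mu(\ell_t)$.
3. Derive the monomials of $C_{t+1}$ by Step. Keep only these and the remaining polynomials $I_{t'}$.

Finally apply End.

A polynomial $I_{t'}$ is present in round $t$ only if $(t')^-\le t\le t'$. For each of the $k$ possible values of $t'-(t')^-$, at most two indices $t'$ qualify. The total space is therefore $O(k+p)$.

## 4. Replay needs one column per level

### 4.1 The game

A *name* is a nonempty word over $\mathbb Z_Q$ of length at most $d$. There are three kinds of *atoms*, each with a name and a point $a$:

- $(u,a)$, where $|u|<d$;
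- *negative* atoms $(r,a,\neg x)$, where $|r|=d$ and $x$ is a premise token of $r$;
- *positive* atoms $(r,a,x)$, where $|r|=d$, the instance $r$ has a head $(t,i)$, and
$$x=(i,H_i(t),a,h_a(t),h_a(r)).$$

An atom with name $u$ and point $a$ *occupies* the slot $(|u|,a,h_a(u))$.

A set $X$ of atoms is *consistent* if its atoms have distinct names and distinct slots, its positive atoms have distinct tokens, and no two of its atoms carry complementary literals. It *holds* the tokens of its positive atoms.

A *block of height* $j$, for $0\le j\le k$, is an integer interval $(t_0,t_0+q^j]\subseteq(0,T]$ with $q^j\mid t_0$. For $j\ge1$, its *cuts* are the indices $t_0+iq^{j-1}$ with $0<i<q$.

Let $R$ be a set of names. The *heads of* $R$ are the heads of the instances denoted by its words of length $d$. We say that $R$ *protects* an index $t$ if at least one of the following holds:

- **(a)** $t$ is a cut of a block containing the index of a head of $R$;
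- **(b)** for at least $p/2$ rows $i\le p$, some head $(t',i)$ of $R$ has $H_i(t')=H_i(t)$.

Protection is monotone in $R$. If $|R|\le w$, at most $wkq+\Lambda$ indices are protected.

A *play* is a sequence of consistent sets of size at most $w$. It starts with $\emptyset$, and each step adds or deletes one atom. A positive atom $(r,a,x)$ with head $(t,i)$ may be added to $X$ only if:

- **(L1)** $X$ holds all premise tokens of $r$;
- **(L2)** $h_a(t)\ne h_a(t')$ for every $t'\ne t$ protected by $\mathrm{names}(X)\cup\{r\}$.

A set is *good* if it occurs in a play. Subsets of good sets are good. Condition (L2) gives:

> $(*)$ If a step adds a positive atom with token in $S(t,i)$, and the names of the resulting set protect $t$, then that atom has head $(t,i)$.

### 4.2 The last column is unreachable

A set *covers* a fact $v$ if it holds a token of $S(v)$. It *owns* $v$ if it contains a positive atom with head $v$. A column is *alive* if more than $p/2$ of its facts are owned.

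**Lemma 6.** If a good set covers every fact of $C_t$, then column $t$ is alive.

*Proof.* Call a row $i\le p$ *foreign* if some positive atom of the set has its token in $S(t,i)$ and a head other than $(t,i)$.

Suppose a step of a play raises the number of foreign rows to at least $p/2$. Each foreign row $i$ supplies a head $(t',i)$ with $H_i(t')=H_i(t)$. The resulting set therefore protects $t$ by (b), and the added atom contradicts $(*)$.

So fewer than $p/2$ rows are ever foreign. In every other row, covering $(t,i)$ implies owning it. ∎

If column $t\ge1$ becomes alive at some step, that step uses the Step rule. By (L1) and Lemma 6, just before the step column $t-1$ is alive and $g_{t-1}$ is covered. Downward induction gives:

> $(**)$ If no column in $(t,t']$ is alive at moment $\tau$, and column $t'$ is alive at a later moment $\tau'$, then every column in $(t,t']$ becomes alive during $(\tau,\tau']$.

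**Lemma 7.** No good set covers every fact of $C_T$.

*Proof.* A *crossing* of a block is an interval of a play that starts with no column of the block alive and ends with its last column alive. We prove by induction on $j$:

> Every crossing of a block of height $j$ has a moment at which at least $j+1$ columns of the block are alive.

This is clear for $j=0$. For $j\ge1$, let $[\tau_0,\tau_1]$ be a crossing of $B=(t_0,t_q]$, where $t_i=t_0+iq^{j-1}$. Put $B_i=(t_{i-1},t_i]$. Note that $t_i^-=t_{i-1}$ for $0<i<q$.

Suppose that at most $j$ columns of $B$ are alive at each moment of the crossing. By induction, every crossing of $B_i$ within $[\tau_0,\tau_1]$ contains a *$B_i$-moment*: a moment when some column of $B_i$ is alive and no column of $B\setminus B_i$ is.

Let $\tau$ be the last moment of $[\tau_0,\tau_1]$ at which no column of $(t_1,t_q]$ is alive. Throughout $(\tau,\tau_1]$ some column of $B$ is alive, so all cuts of $B$ are protected by (a).

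Two cuts of $B$ differ in exactly one digit. Hence each token covers at most one of the facts $\ell_{t_i},g_{t_i}$ with $0<i<q$. At most $w$ tokens are held at $\tau$, and $q-2>w$. So there is an $i$ with $2\le i\le q-1$ for which neither $\ell_{t_i}$ nor $g_{t_i}$ is covered at $\tau$.

By $(**)$, column $t_i+1$ becomes alive during $(\tau,\tau_1]$. Thus a token covering $g_{t_i}$ is added in that period. By $(*)$, its atom has head $g_{t_i}$. At the moment $\tau_3$ just before this addition, (L1) and Lemma 6 show that column $t_{i-1}$ is alive and $\ell_{t_i}$ is covered.

The same reasoning, applied to the token covering $\ell_{t_i}$, gives a moment $\tau_2\in[\tau,\tau_3)$ at which column $t_i$ is alive.

Now $[\tau,\tau_2]$ is a crossing of $B_i$, so it contains a $B_i$-moment $\tau'>\tau$. At $\tau'$ no column of $(t_0,t_{i-1}]$ is alive, while column $t_{i-1}$ is alive at $\tau_3$. By $(**)$, the interval $[\tau',\tau_3]$ contains a crossing of $B_1$, and hence a $B_1$-moment. This contradicts the choice of $\tau$ and completes the induction.

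By Lemma 6, a play that covers $C_T$ crosses $(0,T]$. At some moment it then has $k+1$ alive columns, which require more than $(k+1)p/2>w$ atoms. This is impossible. ∎

### 4.3 Default moves

Fix a set $R$ of at most $w$ names. Choose a point $a_R$ such that:

1. $h_{a_R}$ separates distinct names in $R$ of equal length;
2. $h_{a_R}(t)\ne h_{a_R}(t')$ whenever $t$ is the index of a head of $R$ and $t'\ne t$ is protected by $R$;
3. $a_R$ is not the point of any premise token of an instance in $R$.

These conditions exclude at most $\Delta<Q-1$ points, so $a_R$ exists.

Let $X$ be good, with names in $R$. Its *core* consists of its atoms whose point is not $a_R$. For a core $Z$ and a name $u\in R\setminus\mathrm{names}(Z)$, define the *default* $\delta_u(Z)$ to be the following atom with name $u$ and point $a_R$:

- if $|u|<d$, the atom $(u,a_R)$;
- if $|u|=d$ and $Z$ does not hold some premise token of $u$, the negative atom for the first such token;
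- otherwise, the positive atom.

In the last case, $u$ is not an End instance by Lemma 7, so the positive atom exists.

**Lemma 8.** If $u\in R$ and $X$ is good with names in $R\setminus\{u\}$, then $X\cup\{\delta_u(\mathrm{core}\,X)\}$ is good and has the same core.

*Proof.* The new set has at most $w$ atoms, with distinct names. By condition 1, the new slot is unoccupied. By condition 3, $X$ holds a premise token of an instance in $R$ exactly when its core does. So a negative default is consistent with $X$.

The token of a positive default differs from every held token by condition 1, and from every negated token by condition 3. For this atom, (L1) holds by definition and (L2) holds by condition 2.

The core is unchanged because the new atom has point $a_R$. ∎

## 5. The degree lower bound

Let $\mathcal A$ be the ring of $\mathbb F$-valued functions on good sets. For a set $X$ of atoms, let $[X]\in\mathcal A$ take the value 1 at $Y$ if $X\subseteq Y$, and 0 otherwise.

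Then $[X][X']=[X\cup X']$, and $[X]=0$ unless $X$ is good. The functions $[X]$ with $X$ good form a basis, since their evaluation matrix is triangular.

For a name $u$, put
$$\theta_u=\sum_{b\text{ named }u}[\{b\}],\qquad E(X,u)=[X]\,(\theta_u-1).$$
Thus $\theta_u(Y)$ indicates whether $u\in\mathrm{names}(Y)$. Define
$$\mathcal A_n=\mathrm{span}\{[X]:|X|\le n\},\qquad J_n=\mathrm{span}\{E(X,u):|X|<n\}.$$
We have $J_0=0$, $J_n\subseteq\mathcal A_n$ and $\mathcal A_mJ_n\subseteq J_{m+n}$.

**Lemma 9.** For $1\le n\le w$, $\ J_n\cap\mathcal A_{n-1}=J_{n-1}$.

*Proof.* Only the inclusion from left to right needs proof. Let $f\in J_n\cap\mathcal A_{n-1}$.

*Localization.* The function $E(X,u)$ is zero if $X$ is not good or $u\in\mathrm{names}(X)$. So, modulo $J_{n-1}$, we can write $f=\sum_Rf_R$, where $R$ ranges over sets of $n$ names. Here $f_R$ is a combination of terms $E(X,u)$ with $X$ good, $|X|=n-1$ and $\mathrm{names}(X)\cup\{u\}=R$.

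The basis elements of size $n$ in $f_R$ have name set exactly $R$, so they cannot cancel against those of another summand. Hence each $f_R$ lies in $\mathcal A_{n-1}$. It suffices to show that $f_R\in J_{n-1}$.

Fix $R$, and call a good set *full* if its name set is $R$. Every $E(X,u)$ with $u\in R$ vanishes on full sets, and so does $f_R$.

*Reduction.* Call a good set $X$ with names in $R$ *reduced* if it contains no default $\delta_u(\mathrm{core}\,X)$. If $X$ contains such a default $\delta$, put $X'=X\setminus\{\delta\}$. Then
$$[X]=E(X',u)+[X']-\sum_{b\text{ named }u,\ b\ne\delta}[X'\cup\{b\}].$$
Compare $X$ with the good sets in the last two terms. Each of them is smaller, or has the same size and a larger core, or has the same size and core and fewer defaults. So repeated rewriting terminates.

Applied to $f_R$, the rewriting involves only sets of size at most $n-1$. It gives $f_R=f'+g$, where $f'\in J_{n-1}$ vanishes on full sets and $g$ is a combination of functions $[X]$ with $X$ reduced. In particular, $g$ vanishes on full sets.

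*Independence.* Suppose $g\ne0$. Among the sets with nonzero coefficient in $g$, choose $X$ with smallest core, and subject to that with smallest size. By repeated use of Lemma 8,
$$X^+=X\cup\{\delta_u(\mathrm{core}\,X):u\in R\setminus\mathrm{names}(X)\}$$
is full.

Suppose $Y\subseteq X^+$ has nonzero coefficient in $g$. Then $\mathrm{core}\,Y\subseteq\mathrm{core}\,X$, so the cores are equal by minimality. Since $Y$ is reduced, it contains none of the added defaults. Thus $Y\subseteq X$, and $Y=X$ by minimality.

Therefore $g(X^+)$ is the nonzero coefficient of $[X]$, a contradiction. So $g=0$ and $f_R\in J_{n-1}$. ∎

### Interpreting the formula

Each good set $X$ defines a total assignment to the variables of $F$. We regard the root as always occupied, with the empty name.

- A token is true exactly when $X$ holds it.
- The variable $\alpha_\sigma$ is true exactly when $\sigma$ is occupied.
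- The bits $\mathrm{name}(\sigma)$ encode the occupant's name, and are all zero if there is no occupant. Gates take the values computed from these bits.
- The variable $\mathrm{sel}_{\sigma,\lambda}$ is true exactly when $\sigma$ has an occupant carrying $\lambda$.
- The variable $\pi_{\sigma,c,\sigma'}$ is true exactly when, for some $u$, the slots $\sigma$ and $\sigma'$ have occupants named $u$ and $uc$.
- In each chain at most one $y_j$ is now true. For $i\ge1$, set $e_i=\sum_{j>i}y_j$.

Evaluation at these assignments defines a ring homomorphism $f\mapsto f^*$ from polynomials to $\mathcal A$, with $\bar x^*=1-x^*$.

**Every variable maps into $\mathcal A_2$.** By consistency, a token maps to the sum of $[\{b\}]$ over the positive atoms $b$ carrying it. A variable determined by the occupant of one slot maps to an affine combination of the functions $[\{b\}]$ for the atoms of that slot. A variable $\pi_{\sigma,c,\sigma'}$ maps to a sum of products of at most two such functions. The chain variables are sums of variables already considered.

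**Every axiom maps into $J_2$.** The logical axioms map to zero, as does every clause satisfied by all these assignments. By consistency and the definition of atoms, that includes every clause of $F$ except the first clause of each chain (F2).

That clause, for $\sigma$ and $c$, fails exactly when $\sigma$ has an occupant named $u$ and $uc\notin\mathrm{names}(X)$. Its image is $1-\theta_c$ if $\sigma$ is the root, and otherwise
$$\sum_{b\text{ occupying }\sigma}[\{b\}]\,\bigl(1-\theta_{\mathrm{name}(b)c}\bigr).$$
Both lie in $J_2$.

### Proof of Proposition 3

Suppose $F$ has a PC or PCR refutation of degree at most $w/2$. We show by induction that every line maps into $J_w$. This holds for axioms and is preserved by linear combinations.

If $yf$ is inferred from a nonzero line $f$, then $\deg f\le w/2-1$. By Lemma 9,
$$f^*\in J_w\cap\mathcal A_{w-2}=J_{w-2},$$
and so $y^*f^*\in J_w$.

The last line gives $1\in J_w\cap\mathcal A_0=J_0=0$. This is false, because $\emptyset$ is good. Hence every refutation has degree greater than $w/2$.

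Section 3 gives the space bound in PCR. To obtain it in PC too, add for each variable $y$ a new variable $y'$ and the clauses $y\vee y'$ and $\neg y\vee\neg y'$. PC derives
$$y+y'-1=yy'-(1-y)(1-y')$$
in constant space. Using these identities, it derives the PCR translation of any clause of $F$, with $y'$ in place of $\bar y$, in constant space. It can therefore follow the refutation of Section 3 with constant additional space.

The lower bound is unaffected. Extend each assignment above by $y'=\neg y$, so that the new clauses map to zero. ∎

## 6. Choosing the code

**Proof of Theorem 1.** Take $k=s$, $p=4s$, $w=2s^2$ and $q=w+3$. Let $M$ be the least power of two with $M\ge4wq$. Embed the indices in a field of order $2^n>\max(T,M)$, where $n=O(s\log s)$.

Choose $p$ independent uniformly random polynomials of degree less than $w$ over this field. Let $H_i(t)$ be the first $\log_2M$ bits of the value of the $i$th polynomial at $t$. The code has a circuit of size $s^{O(1)}$, and the codewords of any $w$ distinct indices are independent and uniform.

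For a fixed set $W$ of $w$ pairs and a fixed index $t$, the probability of agreement in at least $p/2$ rows is at most
$$2^p(w/M)^{p/2}\le q^{-2s}.$$
By a union bound, the probability that some $W$ has $w$ such indices is at most
$$\bigl((T+1)\,pM\,q^{-2s}\bigr)^w\le(2pM\,q^{-s})^w=o(1).$$
So with probability $1-o(1)$ the code has list size $w$. Proposition 3 gives size $s^{O(1)}$, space $O(s)$, and degree greater than $w/2=s^2$. ∎

**Proof of Theorem 2.** We use the following theorem of Guruswami, Umans and Vadhan [GUV]. For each constant $\gamma>0$ and all $2\le K\le N$, there is a map $\Gamma:[N]\times[D]\to[M]$, computable in time polynomial in $\log N$, with
$$D=O\bigl((\log N\log K)^{1+1/\gamma}\bigr),\qquad M\le D^2K^{1+\gamma},$$
such that every set of $n\le K$ elements of $[N]$ has at least $3Dn/4$ neighbours.

Take $\gamma\ge2$, $q=k^3$, $N=q^k+1$, $K=2k+1$, $p=D$ and $H_i(t)=\Gamma(t,i)$. Then $p\le k^{1+1/\gamma+o(1)}$, so $q\ge w+3$ for large $k$.

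If $K$ indices each agreed with a set of at most $w$ pairs in at least $p/2$ rows, they would have at most $w+Kp/2<3Kp/4$ neighbours. So the code has list size $2k$.

Expansion also makes the codewords distinct. Thus $M^p>q^k$, and since $M=k^{O(1)}$, we get $p=\Omega(k)$.

Put $s=p$. Proposition 3 gives size $s^{O(1)}$, space $O(s)$ and degree $\Omega(ks)$. The degree is at least $s^{2-\varepsilon}$ once $\gamma$ and then $k$ are large enough. ∎
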